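# The Calogero–Moser derivative NLS with large data: generic global existence and continuation through blow-up

Claude

*Autonomous unpublished manuscript*

**Abstract.** The focusing Calogero–Moser derivative NLS is globally well posed in the Hardy space $L^2_+(\mathbb R)$ below mass $2\pi$, and it has smooth blow-up solutions just above that mass. We prove three results for arbitrary mass. First, generic data have global solutions, so every finite-time blow-up is unstable. Second, every datum in $L^2_+$ has a canonical global weak solution, which recovers its mass and regularity outside a closed set of times of measure zero. Third, a generic solution has bounded Sobolev norms if its Lax operator is nonnegative, and otherwise its Sobolev norms tend to infinity.

## 1. Introduction

We study
$$i\partial_tu+\partial_x^2u+2u\,D\Pi(|u|^2)=0,\qquad D=-i\partial_x, \tag{CM}$$
where $\Pi$ is the orthogonal projection onto $L^2_+=\{f\in L^2(\mathbb R):\operatorname{supp}\hat f\subset[0,\infty)\}$. Put $H^s_+=H^s\cap L^2_+$ and $\mathcal S_+=\mathcal S\cap L^2_+$, and let $\|\cdot\|$ be the $L^2$ norm. The equation is mass-critical. Its Lax operator is
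$$L_uf=Df-u\,\Pi(\bar uf).$$

### Previous results

Gérard and Lenzmann [GL] proved global well-posedness in $H^1_+$ for $\|u_0\|^2\le2\pi$. They also showed that $N$-solitons with $N\ge2$ are global and satisfy $\|u(t)\|_{H^s}\sim|t|^{2s}$. They asked whether large data have global solutions, whether every datum in $L^2_+$ has one, and whether the growth of multi-solitons is stable.

The best results since then are the following.

- Killip, Laurens and Vişan [KLV] proved global well-posedness in $L^2_+$ for mass below $2\pi$, using an explicit formula of the type found by Gérard [G]. Small solutions scatter [H, KLMV].
- Hogan and Kowalski [HK] found unbounded solutions with mass arbitrarily close to $2\pi$. Kim, Kim and Kwon [KKK] constructed finite-time blow-up from data in $\mathcal S_+$. Blow-up rates are studied in [JKKK].
- Kim and Kwon [KK] proved soliton resolution for $H^1$ blow-up solutions, and for $H^{1,1}$ solutions assumed to be global.
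- Tian and Zhang [TZ] treat large $L^2_+$ solutions on their maximal interval of existence. They obtain soliton resolution and quantization of the mass defect under additional structural hypotheses.
- On the torus, Chen and Lenzmann [CL] classified blow-up for finite-gap data through the eigenvalues of a finite matrix. They showed that an explicit family of blow-up solutions is unstable, and noted that the bubble parameters extend analytically past the blow-up time. They also announce explicit rational blow-up solutions on the line.

To my knowledge, these works leave open whether blow-up can occur for an open set of data, what happens to a general solution after blow-up, and whether the growth of Sobolev norms is stable. We answer these three questions.

### Results

The nonlinearity $\mathcal N(u)=2uD\Pi(|u|^2)$ has Fourier transform
$$\frac1\pi\int_0^\xi\hat u(\xi-\eta)\,\eta\,\widehat{|u|^2}(\eta)\,d\eta=O(\xi^{3/2}\|u\|^3).$$
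It is therefore a continuous cubic map from $L^2_+$ to $H^{-3}$, and (CM) makes sense in distributions for $u\in L^\infty_tL^2_+$. Let $G$ be the operator on $L^2_+$ given by $\widehat{Gf}=i\partial_\xi\hat f$ on $(0,\infty)$.

**Theorem 1 (global flow).** There is a unique continuous map $\Phi:\mathbb R\times L^2_+\to H^{-1}$ such that $\Phi(t,u(0))=u(t)$ for every solution $u\in C(\mathbb R;H^2_+)$ of (CM).

Let $u_0\in L^2_+$ and $u(t)=\Phi(t,u_0)$. Then $u(t)\in L^2_+$ and $\|u(t)\|\le\|u_0\|$. Call $t$ *regular* if equality holds, and let $\mathcal T(u_0)$ be the set of the remaining, *singular*, times.

**(a)** The set $\mathcal T(u_0)$ is closed and has Lebesgue measure zero. The function $u$ solves (CM) in distributions on all of $\mathbb R\times\mathbb R$, with $u(0)=u_0$.

**(b)** The set of pairs $(t,u_0)$ with $t$ regular is open in $\mathbb R\times L^2_+$. On this set, $\Phi$ is continuous from $\mathbb R\times H^k_+$ to $H^k_+$ for each integer $k\ge0$. If $t$ is regular, then $\Phi(t',u(t))=u(t+t')$ for all $t'$, and
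$$\langle F(L_{u(t)})u(t),u(t)\rangle=\langle F(L_{u_0})u_0,u_0\rangle$$
for all bounded Borel functions $F$.

**(c)** A time $t_0$ is singular if and only if the closure of $G+2t_0L_{u_0}$ has a real eigenvalue. These eigenvalues $y_1,\dots,y_n$ are simple and finite in number. As $t\to t_0$ through regular times,
$$|u(t)|^2dx\to|u(t_0)|^2dx+2\pi\sum_{j=1}^n\delta_{y_j}$$
narrowly, and $\|u(t)\|_{H^s}\to\infty$ for all $s>0$.

**(d)** If $u_0\in H^2_+$, the maximal $H^2$ solution is the restriction of $u$ to the component of $\mathbb R\setminus\mathcal T(u_0)$ containing $0$.

Thus a smooth solution that blows up is smooth again at almost every later time, with its original mass and energy. Some selection principle is necessary, since restarting from $u(t_0)$ at a singular time gives a second weak solution with smaller mass. Ours is the only continuation that depends continuously on the data.

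**Theorem 2 (generic global existence).** Let $\mathcal G=\{u_0\in L^2_+:\mathcal T(u_0)=\emptyset\}$, and let $X$ be $\mathcal S_+$ or $H^s_+$ with $s\ge0$. Then $\mathcal G\cap X$ is a dense $G_\delta$ subset of $X$. Moreover, $\mathcal G$ has full measure for every Gaussian measure of full support on $Y=\{u\in H^1_+:x^2u\in L^2\}$.

By Theorem 1(b), data in $\mathcal G\cap H^k_+$ have solutions in $C(\mathbb R;H^k_+)$.

**Theorem 3 (long-time dichotomy).** Let $u_0\in L^2_+$.

**(a)** If $L_{u_0}$ has no eigenvalue, then $\mathcal T(u_0)$ is bounded. If also $u_0\in H^k_+$ with $k\in\mathbb N$, then $\limsup_{|t|\to\infty}\|u(t)\|_{H^k}<\infty$.

**(b)** If $L_{u_0}$ has a negative eigenvalue, then for every $s>0$, $\|u(t)\|_{H^s}\to\infty$ as $|t|\to\infty$ through regular times. If also $\hat u_0\in H^2(0,\infty)$, then $\|u(t)\|_{H^s}\gtrsim|t|^{2s}$ for regular $t$ with $|t|$ large.

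**(c)** The spectral conditions in (a) and (b) are open in $L^2_+$. With $X$ as above, every $u_0\in X$ with $L_{u_0}\ge0$ is a limit in $X$ of data in $\mathcal G$ whose Lax operator has no eigenvalue.

In particular, a generic datum in $\mathcal S_+$ has a global smooth solution. Either $L_{u_0}\ge0$ and all its Sobolev norms are bounded, or $\|u(t)\|_{H^s}\gtrsim|t|^{2s}$ for all $s>0$.

It also follows that the growth of a multi-soliton is stable exactly when its Lax operator has a negative eigenvalue. Both cases occur for two-solitons [GL, §6.4], and these examples show that the exponent $2s$ in (b) is sharp.

The main new assertions are Theorem 1(a), the description of the flow beyond the first singular time, and Theorems 2 and 3. For the theory up to the first singular time, compare [KK, TZ, CL].

### Method

Section 3 identifies singular times with real eigenvalues of $G+2tL_{u_0}$. A real eigenvalue $y$ imposes three real conditions on the two parameters $(t,y)$. Section 4 proves that these conditions are always transversal, which gives Theorem 2.

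Section 5 follows the eigenvalues into complex time. If $\mathcal T(u_0)$ had positive measure, Privalov's uniqueness theorem would produce an analytic family of eigenvectors with vanishing boundary trace. Such a family would persist up to $t=0$, where it cannot exist.

## 2. The Lax operator

Write $\mathcal H=L^2_+$, $\langle f,g\rangle=\int f\bar g$ and $\hat f(\xi)=\int e^{-ix\xi}f\,dx$. For $v,w\in\mathcal H$ put $V_{v,w}f=v\,\Pi(\bar wf)$. We use three facts from [GL, Proposition 2.1, §2.2, Lemma A.1].

- (CM) is locally well posed in $H^2_+$, with a lifespan depending only on the $H^2$ norm.
- Along an $H^2_+$ solution, $\partial_tL=[B,L]$ and $\partial_tu=(B-iL^2)u$. Here $B=V_{u,u'}-V_{u',u}+iV_{u,u}^2$ is bounded and skew-adjoint.
- For $w\in\mathcal H$ and $f\in H^1_+$,
$$\|\Pi(\bar wf)\|^2\le\tfrac1{2\pi}\|w\|^2\langle Df,f\rangle.\tag{2.1}$$

### Domains

By Hardy's inequality,
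$$\|\Pi(\bar wf)\|_{\infty}\lesssim\int_0^\infty|\hat f(\xi)|\int_0^\xi|\hat w(\eta)|\,d\eta\,d\xi\lesssim\|w\|\,\|Df\|.$$
So $V_{v,w}\in\mathcal L(H^1_+,\mathcal H)$ depends continuously on $v,w\in\mathcal H$. It is compact for Schwartz $v,w$, hence always. Splitting $u$ at a frequency $\Lambda$ gives
$$\|V_{u,u}f\|\le c_0\|u\|\,\|1_{[\Lambda,\infty)}(D)u\|\,\|Df\|+\Lambda\|u\|^2\|f\|.\tag{2.2}$$
Therefore $L=L_u$ is self-adjoint on $H^1_+$ and bounded below, with essential spectrum $[0,\infty)$.

Call a bounded subset of $\mathcal H$ *tame* if, for some $\Lambda$, the coefficient of $\|Df\|$ in (2.2) is at most $1/2$ on it. Precompact sets and sufficiently small balls are tame. On a tame set there is $\kappa>0$ with $L_u+\kappa\ge1$. If the set is also bounded in $H^{k-1}$, where $k\ge1$, then
$$(L_u+\kappa)^k:H^k_+\to\mathcal H\ \text{ is an isomorphism, with uniform bounds,}\tag{2.3}$$
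and this operator depends continuously on $u\in H^{k-1}_+$. For $k=1$ this follows from (2.2). For larger $k$ it follows by induction, because $V_{u,u}$ is bounded on the algebra $H^j_+$ for $1\le j\le k-1$.

### Commutators

The contraction semigroup $T(\eta)=e^{-i\eta G}$ is given by $\widehat{T(\eta)f}(\xi)=\hat f(\xi+\eta)$ for $\xi>0$. The domain of $G$ is $\{f:\hat f\in H^1(0,\infty)\}$. On it put $I_+f=\hat f(0+)$. Integration by parts gives
$$\langle Gf,g\rangle-\langle f,Gg\rangle=-\tfrac{i}{2\pi}I_+f\,\overline{I_+g}.\tag{2.4}$$
The adjoint $G^*$ is the restriction of $G$ to $\ker I_+$. It is multiplication by $x$, so it has no eigenvalues.

The next computation is that of [GL, §5.1]. Let $h=\Pi(\bar wg)$, where either $g\in H^1_+$ or $v,w\in H^1_+$. Then $\hat h$ is continuous on $[0,\infty)$ and $\hat h(0)=\langle g,w\rangle$. Also
$$\widehat{V_{v,w}g}(\xi)=\frac1{2\pi}\int_0^\xi\hat v(\xi-\sigma)\hat h(\sigma)\,d\sigma,\qquad [T(\eta),V_{v,w}]g=\frac1{2\pi}\int_0^\eta\hat h(\sigma)\,T(\eta-\sigma)v\,d\sigma .$$
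Consequently
$$\widehat{V_{v,w}g}(0+)=0,\qquad\lim_{\eta\to0}\eta^{-1}[T(\eta),V_{v,w}]g=\tfrac1{2\pi}\langle g,w\rangle v.\tag{2.5}$$
Since $[T(\eta),D]=\eta T(\eta)$, we get $\eta^{-1}[T(\eta),L]g\to Cg$ for $g\in H^1_+$, where
$$C=1-\tfrac1{2\pi}\langle\cdot,u\rangle u.$$
Taking $g$ to be an eigenvector and pairing with it gives the identity of [GL], which is modelled on Wu's [W]:
$$L\varphi=\lambda\varphi\quad\Longrightarrow\quad|\langle\varphi,u\rangle|^2=2\pi\|\varphi\|^2.\tag{2.6}$$
In particular, the eigenvalues of $L$ are simple.

For a resolvent $R=(L-\zeta)^{-1}$ we have $[T(\eta),R]=-R[T(\eta),L]R$. Hence $R$ preserves $\operatorname{Dom}G$, and on this domain
$$GR-RG=-iRCR,\qquad I_+LR=0.\tag{2.7}$$
The second identity uses (2.5).

For large $N$ put $J_N=N(L+N)^{-1}$ and $L_N=LJ_N=N(1-J_N)$. Then $J_N\to1$ strongly, and
$$[G,L_N]=-N[G,J_N]=iJ_NCJ_N,\qquad I_+L_N=0,\qquad I_+J_N=I_+.\tag{2.8}$$

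Let $\mathcal D=\operatorname{Dom}G\cap H^1_+$, with norm $\|f\|+\|Gf\|+\|Df\|$. It is a core for both $G$ and $L$, and it embeds compactly in $\mathcal H$. Taking $g=L_Nf$ in (2.4) gives
$$2\operatorname{Im}\langle Gf,L_Nf\rangle=-\langle CJ_Nf,J_Nf\rangle.\tag{2.9}$$
Thus $2\operatorname{Im}\langle Gf,Lf\rangle=-\langle Cf,f\rangle$ on $\mathcal D$. Expanding the square and using (2.4), we obtain for $f\in\mathcal D$ and real $a,b,y,\eta$:
$$\begin{aligned}\|(G+2(a-ib)L-y-i\eta)f\|^2={}&\|(G+2aL-y)f\|^2+\|(2bL+\eta)f\|^2\\&+2b\langle Cf,f\rangle+\tfrac{\eta}{2\pi}|I_+f|^2 .\end{aligned}\tag{2.10}$$

## 3. The explicit formula and the mass defect

Fix $u\in\mathcal H$. For $t=a-ib$ with $b\ge0$, let $A_t$ be the closure of $G+2tL$ on $\mathcal D$.

**Lemma 3.1.** For real $t$, $Z_t(\xi)=e^{-i\xi A_t}$, $\xi\ge0$, is a contraction semigroup. It depends strongly continuously on $(t,u)$, locally uniformly in $\xi$. For $\operatorname{Im}t<0$, the operator $A_t$ has domain $\mathcal D$ and compact resolvent.

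*Proof.* On $\mathcal D$,
$$\operatorname{Im}\langle A_tf,f\rangle=-\tfrac1{4\pi}|I_+f|^2-2b\langle Lf,f\rangle\le2b\kappa\|f\|^2.\tag{3.1}$$
So the operator is closable, and $A_t-z$ is bounded below when $\operatorname{Im}z>2b\kappa$.

For such $z$, suppose $g\perp(A_t-z)\mathcal D$, and put $g_N=J_Ng$. Test against $J_Nf$ with $f\in\operatorname{Dom}G$. By (2.8),
$$\langle Gf,g_N\rangle+\langle f,(2\bar tL-\bar z)g_N\rangle=iN^{-1}\langle J_NCJ_Nf,g\rangle .$$
Hence $g_N\in\operatorname{Dom}G^*$. Taking $f=g_N$ and imaginary parts gives $(\operatorname{Im}z-2b\kappa)\|g_N\|^2\le O(1/N)$. So $g=0$, and $z$ is in the resolvent set.

For real $t$, the Lumer–Phillips theorem gives the semigroup. For $f$ in the common core $\mathcal D$, the vector $A_tf$ is continuous in $(t,u)$, so the Trotter–Kato theorem gives the continuity. For $b>0$, (2.10) shows that the graph norm of $A_t$ is equivalent to the norm of $\mathcal D$. ∎

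Let $t$ be real. By (3.1), $I_+$ extends continuously to $\operatorname{Dom}A_t$. For $f$ in this domain define $W_tf$ by
$$\widehat{W_tf}(\xi)=I_+Z_t(\xi)f,\qquad\xi\ge0 .$$
Differentiating $\|Z_t(\xi)f\|^2$ gives
$$\|1_{[0,\xi]}(D)W_tf\|^2=\|f\|^2-\|Z_t(\xi)f\|^2.\tag{3.2}$$
So $W_t$ extends to a contraction on $\mathcal H$, with $W_0=1$ and $W_tZ_t(\xi)=T(\xi)W_t$. The holomorphic extension of $W_tf$ to the upper half-plane is
$$(W_tf)(z)=\tfrac1{2\pi i}I_+(A_t-z)^{-1}f.\tag{3.3}$$
We **define** $\Phi(t,u)=W_tu$. This is the explicit formula of [KLV].

**Lemma 3.2.** If $(t_n,u_n)\to(t,u)$ in $\mathbb R\times\mathcal H$, the corresponding operators satisfy $W_nf\to W_tf$ weakly in $\mathcal H$ and strongly in $H^{-1}$. In particular, $\Phi$ is continuous into $H^{-1}$.

*Proof.* Let $g\in\mathcal D$ and $\operatorname{Im}z>0$. By (3.3), both $W_n(A_n-z)g$ and $W_t(A_t-z)g$ take the value $I_+g/2\pi i$ at $z$. Also $(A_n-z)g\to(A_t-z)g$, and these limits are dense in $\mathcal H$. Hence $(W_nf)(z)\to(W_tf)(z)$ for all $f$ and $z$, which gives weak convergence.

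By (3.2) and Lemma 3.1, the norms of the frequency truncations converge. So the truncations converge strongly, which gives convergence in $H^{-1}$. ∎

The next proposition is an infinite-dimensional counterpart of the finite-gap analysis in [CL].

**Proposition 3.3.** Let $t\in\mathbb R$. Every eigenvector $\psi$ of $A_t$ with real eigenvalue satisfies
$$I_+\psi=0,\qquad|\langle\psi,u\rangle|^2=2\pi\|\psi\|^2.\tag{3.4}$$
The real eigenvalues $y_1,\dots,y_n$ are simple and finite in number. If $P_t$ is the orthogonal projection onto the span of their eigenvectors, then $W_t^*W_t=1-P_t$. In particular,
$$\|\Phi(t,u)\|^2=\|u\|^2-2\pi n.\tag{3.5}$$

*Proof.* By (2.9) and closure,
$$2\operatorname{Im}\langle A_tf,L_Nf\rangle=-\langle CJ_Nf,J_Nf\rangle,\qquad f\in\operatorname{Dom}A_t.\tag{3.6}$$
For $f=\psi$ the left side vanishes. Letting $N\to\infty$ gives the second identity in (3.4), and (3.1) gives the first. It follows that each real eigenvalue is simple.

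An eigenvector of a contraction with unimodular eigenvalue is also an eigenvector of the adjoint. So these eigenvectors are mutually orthogonal and their span reduces $Z_t$. Bessel's inequality gives $2\pi n\le\|u\|^2$.

Now let $f\in H^1_+$ and $f(\eta)=Z_t(\eta)f$. Integrating (3.6), first for $f\in\operatorname{Dom}A_t$ and then by density, gives
$$\int_0^\xi\langle CJ_Nf(\eta),J_Nf(\eta)\rangle\,d\eta=\langle L_Nf,f\rangle-\langle L_Nf(\xi),f(\xi)\rangle .$$
Use $L_N\ge-\kappa N/(N-\kappa)$ and let $N\to\infty$. Since $\|f(\eta)\|$ is nonincreasing,
$$\|Z_t(\xi)f\|^2\le\frac{\langle(L+\kappa)f,f\rangle}{\xi}+\frac1{2\pi\xi}\int_0^\xi|\langle Z_t(\eta)f,u\rangle|^2d\eta .\tag{3.7}$$
By density, for every $f\in\mathcal H$, $\lim_{\xi\to\infty}\|Z_t(\xi)f\|^2$ is at most the upper limit of the last term.

Suppose $P_tf=0$. By the Sz.-Nagy dilation theorem, $\langle Z_t(\eta)f,u\rangle$ is the Fourier transform of a finite measure. By the mean ergodic theorem, this measure has no atoms. Wiener's theorem then shows that the last term of (3.7) tends to zero, so $Z_t(\xi)f\to0$.

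By (3.2), $W_t$ is therefore isometric on $\ker P_t$ and zero on $\operatorname{ran}P_t$. ∎

By Lemma 3.2, $\|\Phi(t,u)\|$ is lower semicontinuous. Together with (3.5), this shows that
$$\Sigma=\{(t,u):t\in\mathcal T(u)\}\ \text{ is closed in }\mathbb R\times\mathcal H.\tag{3.8}$$
Off $\Sigma$ the operators $W_t$ are isometries. So there $W_t$ is strongly continuous in $(t,u)$, and $\Phi$ is continuous into $\mathcal H$.

For completeness we check the formula of [KLV] for classical solutions of any mass.

**Lemma 3.4.** Let $u\in C(I;H^2_+)$ be the maximal solution with datum $u_0$. For $t\in I$, the operator $W_t$ associated with $u_0$ is unitary, $u(t)=W_tu_0$, and $W_tL_{u_0}=L_{u(t)}W_t$. Moreover, $I$ is the component of $\mathbb R\setminus\mathcal T(u_0)$ containing $0$.

*Proof.* Let $U'=BU$ with $U(0)=1$, and put $\tilde U(t)=U(t)e^{-itL(0)^2}$. By the Lax equations, $\tilde U$ is unitary, $\tilde UL(0)=L(t)\tilde U$, and $u(t)=\tilde Uu_0$.

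By (2.5), $B$ preserves $\operatorname{Dom}G$, $I_+B=0$, and
$$[G,B]=\tfrac1{2\pi}\big(\langle\cdot,Lu\rangle u+\langle\cdot,u\rangle Lu\big).$$
On $H^1_+$ the right side equals $2L-CL-LC$.

The unitary $U_N=Ue^{-itL_N(0)^2}$ solves $U_N'=(B-iL_N^2)U_N$. Its generator is bounded and norm-continuous in $t$ on both $\mathcal H$ and $\operatorname{Dom}G$, and it is annihilated by $I_+$. Hence, for $f\in\mathcal D$, we have $I_+U_Nf=I_+f$ and
$$U_N^*GU_Nf=Gf+\int_0^tU_N^*\big([G,B]+J_NCJ_NL_N+L_NJ_NCJ_N\big)U_Nf\,dt' .$$
As $N\to\infty$, $U_Nf\to\tilde Uf$ in $H^1$. The operator in parentheses tends to $2L$ strongly and boundedly from $H^1_+$ to $\mathcal H$. Therefore
$$G\tilde Uf=\tilde UA_tf,\qquad I_+\tilde Uf=I_+f .$$
These identities extend to $\operatorname{Dom}A_t$. It follows that $T(\xi)\tilde U=\tilde UZ_t(\xi)$, and then $\widehat{\tilde Uf}(\xi)=I_+Z_t(\xi)f$. So $\tilde U=W_t$, and $I$ contains no singular time.

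Suppose a finite endpoint of $I$ were regular. Then the orbit near that endpoint would be precompact in $\mathcal H$. The norms $\|(L_{u(t)}+\kappa)^ju(t)\|$, $j=1,2$, are conserved. By (2.3), $u(t)$ would be bounded in $H^1$, and then in $H^2$. This contradicts maximality. ∎

## 4. Transversality and the proof of Theorem 2

Regard $Y$ as a real separable Hilbert space. We treat two eigenvalue problems together, since the second is needed for Theorem 3. Each has a parameter $p$ and a unimodular function $\theta=\theta_p$.

- **Case I.** Here $p=(t,y)\in\mathbb R^2$ with $t\ne0$, and $\theta=e^{i(x-y)^2/4t}$. Call $(u,p)$ *resonant* if $y$ is an eigenvalue of $A_t$.
- **Case II.** Here $p=\lambda>0$ and $\theta=e^{-i\lambda x}$. Call $(u,p)$ *resonant* if $\lambda$ is an eigenvalue of $L_u$.

For $u\in Y$ define a Hilbert–Schmidt operator $K$ on $\mathcal H$ and a vector $\phi\in\mathcal H$ by
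$$Kh=i\,\Pi\Big(\overline{\theta u}\int_{-\infty}^x\theta uh\Big),\qquad\phi=\Pi(\overline{\theta u}).$$
The map $(u,p)\mapsto\theta_pu\in L^2$ is $C^1$, because $x^2u\in L^2$. So $K$ and $\phi$ are $C^1$ in $(u,p)$. Directly from the definition,
$$K-K^*=i\langle\cdot,\phi\rangle\phi.\tag{4.1}$$

**Lemma 4.1.** Let $(u,p)$ be resonant, with eigenvector $\psi$, and put $h=\Pi(\bar u\psi)$. Then $1$ is an algebraically simple eigenvalue of $K$ with eigenvector $h$, and
$$\langle h,\phi\rangle=0,\qquad K^*h=h,\qquad\psi=i\bar\theta\int_{-\infty}^x\theta uh.\tag{4.2}$$

*Proof.* In Case I, we have $A_t^*\psi=y\psi$. Test this against $\Pi f$ with $f\in\mathcal S$, and use $G\Pi f=\Pi(xf)$. This gives $(x-y+2tD)\psi=2t\,uh$ in distributions. In Case II, we have $(D-\lambda)\psi=uh$.

Both equations say that $(\theta\psi)'=i\theta uh\in L^1$. Since $\psi\in L^2$, the limits of $\theta\psi$ at $\pm\infty$ vanish. This gives the formula for $\psi$, together with $\langle h,\phi\rangle=0$ and $Kh=h\ne0$. By (4.1), $K^*h=h$.

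Conversely, suppose $Kh_1=h_1$. By (4.1), $\langle h_1,\phi\rangle=0$. So $\psi_1=i\bar\theta\int_{-\infty}^x\theta uh_1$ is $O(\langle x\rangle^{-2})$, and $h_1=\Pi(\bar u\psi_1)$. The function $\psi_1$ solves the same differential equation, so $\psi_1\in H^1$.

On $\xi<0$, that equation reads $(i\partial_\xi+2t\xi-y)\hat\psi_1=0$ or $(\xi-\lambda)\hat\psi_1=0$. Neither has a nonzero $L^2$ solution. Hence $\psi_1$ belongs to $\mathcal D$ and lies in the eigenspace, which is one-dimensional by (3.4) or (2.6).

Thus $\ker(1-K)=\mathbb Ch$. Since $K^*h=h$, the vector $h$ is not in the range of $1-K$. ∎

Near a resonant point, the simple eigenvalue and its eigenvector continue as $C^1$ functions $\mu(u,p)$ and $h(u,p)$. By Lemma 4.1, all nearby resonant points satisfy
$$F(u,p):=\big(\operatorname{Re}\mu-1,\ \langle h,\phi\rangle\big)=0\in\mathbb R\times\mathbb C .$$

**Lemma 4.2.** At every resonant point, $d_uF:Y\to\mathbb R\times\mathbb C$ is onto.

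*Proof.* Replacing $u$ by $(1+\varepsilon)u$ multiplies $K$ by $(1+\varepsilon)^2$. So $d_uF[u]=(2,0)$. It remains to show that $\ell(w)=d_u\langle h,\phi\rangle[w]$ maps onto $\mathbb C$.

*Step 1: a formula for $\ell$.* Since $\phi\perp h$, there is $g\perp h$ with $(1-K^*)g=\phi$. Differentiating $Kh=\mu h$ in the direction $w$ gives $(1-K)\dot h=\dot Kh-\dot\mu h$. Thus $\langle\dot h,\phi\rangle=\langle\dot Kh,g\rangle$. Adding $\langle h,\dot\phi\rangle=\int\theta wh$, we find
$$\ell(w)=\int\theta wh\,\Gamma\,dx+\int\overline{wg}\,\psi\,dx,\qquad\Gamma(x)=1+i\int_x^\infty\overline{\theta ug}.\tag{4.3}$$

Put $\beta=\langle\phi,g\rangle=\langle(1-K^*)g,g\rangle$. By (4.1), $\operatorname{Im}\beta=|\beta|^2/2$. Therefore $|\Gamma(-\infty)|=|1+i\beta|=1$. Also $\Gamma(+\infty)=1$, and both limits are approached at rate $O(|x|^{-2})$.

Since $\Gamma$ and $\psi$ are bounded, (4.3) defines a bounded real-linear map on all of $L^2(\mathbb R)$. The subspace $\ell(Y)\subset\mathbb C$ is closed, so it equals $\ell(\mathcal H)$.

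*Step 2: a distant wave packet.* Let $\varsigma=-\operatorname{sgn}t$ in Case I and $\varsigma=1$ in Case II. Choose a nonzero $\chi\ge0$ in $C_c^\infty$, supported in $\{1<\varsigma x<2\}$, and put
$$w_R=\bar\theta\,\chi(x/R).$$

We claim that $\|(1-\Pi)w_R\|\to0$ as $R\to\infty$. In Case II this follows from $\hat w_R(\xi)=R\hat\chi(R(\xi-\lambda))$. In Case I, for $\xi\le0$, the phase in the integral for $\hat w_R(\xi)$ has derivative of modulus
$$|\xi+(x-y)/2t|\gtrsim|\xi|+R$$
on the support. One integration by parts gives $|\hat w_R(\xi)|\lesssim(|\xi|+R)^{-1}$, which proves the claim.

By dominated convergence, $\int\overline{w_Rg}\,\psi\to0$ and
$$\int\chi(x/R)\,h\,dx=\int\bar u\psi\;\overline{(\Pi\chi)(x/R)}\,dx\to\langle\psi,u\rangle\,\overline{(\Pi\chi)(0)} .$$
Replacing $\Gamma$ by $\Gamma(\varsigma\infty)$ in $\ell(w_R)$ costs $O(R^{-3/2})$. Hence, for every $c\in\mathbb C$,
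$$\ell(c\,\Pi w_R)\to c\;\Gamma(\varsigma\infty)\,\langle\psi,u\rangle\,\overline{(\Pi\chi)(0)} .$$
Here $|\Gamma(\varsigma\infty)|=1$, and $\langle\psi,u\rangle\ne0$ by (3.4) or (2.6). Finally $(\Pi\chi)(0)=\frac1{2\pi i}\int\chi(x)\,dx/x\ne0$. So $\ell(\mathcal H)=\mathbb C$. ∎

**Proof of Theorem 2.** Fix a dense real subspace $Y_0\subset Y$. At a resonant point, choose a three-dimensional $E\subset Y_0$ on which $d_uF$ is bijective, and write $u=v+v^\perp\in E\oplus E^\perp$. By the implicit function theorem, $\{F=0\}$ is locally a $C^1$ graph $v=\gamma(v^\perp,p)$.

Take a small closed product neighbourhood $\mathcal U\times\mathcal P$ of the point, with $\mathcal P$ compact. The set
$$\mathcal B=\{u\in\mathcal U:F(u,p)=0\text{ for some }p\in\mathcal P\}$$
is closed. It meets each translate of $E$ in a Lebesgue null set, because $p$ has at most two real components. By separability, countably many such sets cover all $u\in Y$ that are resonant for some $p$.

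First take $Y_0=\mathcal S_+$. Each $\mathcal B\cap\mathcal S_+$ is then closed and nowhere dense in $\mathcal S_+$. By Baire's theorem and Proposition 3.3,
$$\{u\in\mathcal S_+\cap\mathcal G:\ L_u\text{ has no positive eigenvalue}\}\ \text{ is dense in }\mathcal S_+,\tag{4.4}$$
and hence in each $H^s_+$. By (3.8), the set $\{u:\mathcal T(u)\cap[-n,n]=\emptyset\}$ is open in $\mathcal H$ for each $n$. So $\mathcal G$ is a $G_\delta$.

For a Gaussian measure of full support, take $Y_0$ to be its Cameron–Martin space. By Fubini's theorem, $\mathcal B+v$ has measure zero for almost every $v\in E$. Translations by $E$ preserve null sets, so $\mathcal B$ is null. ∎

## 5. The singular times have measure zero

Fix $u\in\mathcal H$ and let $\mathbb C_-=\{\operatorname{Im}t<0\}$. By Lemma 3.1, $A_t:\mathcal D\to\mathcal H$ is a holomorphic family on $\mathbb C_-$ with compact resolvent.

Near an eigenvalue $z_*$ of $A_{t_*}$, the Riesz projection has finite rank $m$ and is holomorphic in $t$ with values in $\mathcal L(\mathcal H,\mathcal D)$. In a holomorphic basis of its range, $A_t$ is a holomorphic $m\times m$ matrix $M(t)$, and $I_+$ is a holomorphic row vector $r(t)$.

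**Lemma 5.1.** The set $\mathcal V$ of $t\in\mathbb C_-$ for which $A_t$ has an eigenvector in $\ker I_+$ has no accumulation point in $\mathbb C_-$.

*Proof.* Let $t_n\in\mathcal V$ converge to $t_*$ with $\operatorname{Im}t_*\le0$. Choose $\psi_n$ with $A_{t_n}\psi_n=z_n\psi_n$, $I_+\psi_n=0$ and $\|\psi_n\|=1$.

By (2.10), $\langle C\psi_n,\psi_n\rangle\le0$, that is, $|\langle\psi_n,u\rangle|^2\ge2\pi$. Along a subsequence, $\psi_n\rightharpoonup\psi\ne0$. By (2.4),
$$\langle\psi_n,(G+2\bar t_nL)f\rangle=z_n\langle\psi_n,f\rangle,\qquad f\in\mathcal D.$$
Choosing $f$ with $\langle\psi,f\rangle\ne0$ shows that $z_n$ has a finite limit $z_*$.

If $t_*=0$, the limiting identity says $G^*\psi=z_*\psi$, which is impossible. So $\mathcal V$ avoids a neighbourhood of $0$.

Suppose now that $t_*\in\mathbb C_-$ and $t_n\ne t_*$. Then $z_*$ is an eigenvalue of $A_{t_*}$. The common kernel of the rows $r,rM,\dots,rM^{m-1}$ is the largest $M$-invariant subspace of $\ker r$. So $M(t)$ has an eigenvector in $\ker r(t)$ exactly when the determinant of these rows vanishes.

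That determinant is holomorphic and vanishes at $t_n$ for large $n$, so it vanishes identically. Thus $t_*$ is an interior point of $\mathcal V$.

The set of accumulation points is therefore open and closed in $\mathbb C_-$. It avoids a neighbourhood of $0$, so it is empty. ∎

For real $t_0$ let $\Delta_\delta(t_0)$ be the triangle $\{t_0+a-ib:|a|<b<\delta\}$.

**Lemma 5.2.** Let $t_0,y\in\mathbb R$ and $A_{t_0}\psi_0=y\psi_0$, with $\|\psi_0\|=1$. For small $\delta$ there are holomorphic maps $z:\Delta_\delta(t_0)\to\mathbb C$ and $\psi:\Delta_\delta(t_0)\to\mathcal D$ with $\ker(A_t-z(t))=\mathbb C\psi(t)$. As $t\to t_0$ in the triangle, $\psi(t)\to\psi_0$ in $\mathcal H$ and $I_+\psi(t)\to0$.

*Proof.* Write $t=t_0+a-ib$. All $o(\cdot)$ terms refer to $b\to0$, uniformly for $|a|<b$.

*Step 1: a lower bound.* We claim that there is $c>0$ such that, for small $b$,
$$\|(A_t-y)f\|\ge c\sqrt b\,\|f\|\qquad\text{for }f\in\mathcal D,\ f\perp\psi_0.\tag{5.1}$$
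Otherwise there are $t_n\to t_0$ and unit vectors $f_n\perp\psi_0$ with $\|(A_{t_n}-y)f_n\|^2=o(b_n)$. By (2.10),
$$\|(A_{t_0+a_n}-y)f_n\|^2+4b_n^2\|Lf_n\|^2+2b_n=\tfrac{b_n}{\pi}|\langle f_n,u\rangle|^2+o(b_n).$$
Hence $\liminf|\langle f_n,u\rangle|^2\ge2\pi$. Since $|a_n|<b_n$, we also get $(A_{t_0}-y)f_n\to0$. A weak limit point of $(f_n)$ is then a nonzero element of $\ker(A_{t_0}-y)$ orthogonal to $\psi_0$. This contradicts Proposition 3.3.

*Step 2: an approximate eigenvector in $\mathcal D$.* By (2.8) and closure, $J_N$ maps $\operatorname{Dom}A_{t_0}$ into $\mathcal D$, and
$$I_+J_N\psi_0=0,\qquad(A_{t_0}-y)J_N\psi_0=-iN^{-1}J_NCJ_N\psi_0 .$$
Also $\|LJ_N\psi_0\|=N\|(1-J_N)\psi_0\|=o(N)$.

Take $N=\omega(b)/\sqrt b$, where $\omega(b)\to\infty$ so slowly that $\omega(b)\|(1-J_N)\psi_0\|\to0$. Put $q=J_N\psi_0/\langle J_N\psi_0,\psi_0\rangle$. Then $q\to\psi_0$, $\langle q,\psi_0\rangle=1$, $I_+q=0$, and
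$$\|(G+2\tau L-y)q\|=o(\sqrt b)\qquad\text{for }\tau=t\text{ and }\tau=\bar t.\tag{5.2}$$

*Step 3: a Grushin reduction.* Let $|z-y|<\frac c2\sqrt b$. Suppose that $f\in\mathcal D$, $f\perp\psi_0$ and
$$(A_t-z)f=g+\alpha\psi_0 .$$
Pair this with $q$. By (2.4), (5.2) and $\langle f,q\rangle=\langle f,q-\psi_0\rangle$, we get $|\alpha|\le2\|g\|+o(\sqrt b)\|f\|$. By (5.1), we have $\frac c2\sqrt b\|f\|\le\|g\|+|\alpha|$. So, for small $b$,
$$\sqrt b\,\|f\|+|\alpha|\lesssim\|g\|.\tag{5.3}$$

In particular, the operator
$$(f,\alpha)\mapsto\big((A_t-z)f-\alpha\psi_0,\ \langle f,\psi_0\rangle\big)$$
from $\mathcal D\times\mathbb C$ to $\mathcal H\times\mathbb C$ is injective. It is Fredholm of index zero, hence invertible. Let $(\psi,\alpha)$ be the preimage of $(0,1)$. It is holomorphic in $(t,z)$.

The vector $\psi-q$ is orthogonal to $\psi_0$, and by (5.2),
$$(A_t-z)(\psi-q)=(\alpha+z-y)\psi_0+o(\sqrt b).$$
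So (5.3) gives $\psi-q=o(1)$ and $\alpha(t,z)=y-z+o(\sqrt b)$.

By Rouché's theorem, $\alpha(t,\cdot)$ has exactly one zero $z(t)$ in $|z-y|<\frac c4\sqrt b$. This zero is simple, so it is holomorphic in $t$. Then $\psi(t)=\psi(t,z(t))$ is an eigenvector and tends to $\psi_0$. It spans the eigenspace by (5.3). Finally, (3.1) gives
$$\tfrac1{4\pi}|I_+\psi(t)|^2\le\big(|z(t)-y|+2b\kappa\big)\|\psi(t)\|^2\to0.\qquad∎$$

We use the following form of Privalov's theorem [D, Chapter 10]. A bounded holomorphic function on a Jordan domain with rectifiable boundary has nontangential limits almost everywhere. If these limits vanish on a set of positive length, the function is identically zero.

**Proposition 5.3.** $\mathcal T(u)$ has Lebesgue measure zero.

*Proof.* For each $t_0\in\mathcal T(u)$, choose a real eigenvalue and apply Lemma 5.2. By (3.4), we can take $\delta$ rational and so small that
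$$\rho(t)=\frac{I_+\psi(t)}{\langle\psi(t),u\rangle}$$
is holomorphic and bounded by $1$ on $\Delta_\delta(t_0)$. It tends to $0$ at the vertex $t_0$. Its value depends only on the pair $(t,z(t))$, because the eigenspace is one-dimensional.

Choose also a point $t_*\in\Delta_\delta(t_0)$ with rational coordinates. There are only countably many germs at $t_*$ of holomorphic eigenvalue branches. Indeed, $A_{t_*}$ has countably many eigenvalues, and a germ through a given one is among the finitely many roots of the polynomial $\det(z-M(t))$.

Suppose $|\mathcal T(u)|>0$. Then $\delta$, $t_*$ and the germ of $z$ at $t_*$ are all constant on some set $E\subset\mathcal T(u)$ of positive outer measure.

The triangles with vertices in $E$ are convex and contain $t_*$. So their functions $z$ agree on overlaps, and hence so do their functions $\rho$. We obtain a single bounded holomorphic function $\rho$ on
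$$\Omega=\bigcup_{t_0\in E}\Delta_\delta(t_0)=\{a-ib:\operatorname{dist}(a,E)<b<\delta\}.$$
This is a Jordan domain with rectifiable boundary, and $E\subset\partial\Omega$.

At each point of $E$, the vertical approach is nontangential and $\rho$ tends to zero along it. By Privalov's theorem, $\rho\equiv0$. Thus $\Omega\subset\mathcal V$, contradicting Lemma 5.1. ∎

## 6. Proof of Theorem 1

Lemmas 3.2 and 3.4 give the existence of $\Phi$ and part (d). By Theorem 2, every $u_0\in\mathcal H$ is an $L^2$ limit of data $u_n(0)\in\mathcal S_+\cap\mathcal G$. Their solutions $u_n$ are global in $H^2_+$, which proves the uniqueness of $\Phi$. For every regular $t$, we have $u_n(t)\to u(t)$ in $\mathcal H$.

**(a)** The set $\mathcal T(u_0)$ is closed by (3.8) and null by Proposition 5.3. So $u_n(t)\to u(t)$ in $\mathcal H$ for almost every $t$, with uniformly bounded norms. By dominated convergence we may pass to the limit in $H^{-3}$ in
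$$u_n(t)=u_n(0)+i\int_0^t\big(\partial_x^2u_n+\mathcal N(u_n)\big)\,dt' .$$

**(b)** Openness and the case $k=0$ were proved in Section 3. Let $t$ be regular. The flow property follows by passing to the limit in $\Phi(t',u_n(t))=u_n(t+t')$. Passing to the limit in Lemma 3.4 gives
$$W_t(L_{u_0}+\kappa)^{-1}=(L_{u(t)}+\kappa)^{-1}W_t .$$
Since $W_t$ is an isometry taking $u_0$ to $u(t)$, the conservation laws follow.

If $u_0\in H^k_+$, then for $1\le j\le k$,
$$u(t)=(L_{u(t)}+\kappa)^{-j}\,W_t\,(L_{u_0}+\kappa)^ju_0 .$$
Use (2.3), the strong continuity of $W_t$, and induction on $j$. It follows that $u(t)$ lies in $H^j_+$ and is continuous there as a function of $(t,u_0)\in(\mathbb R\times H^k_+)\setminus\Sigma$.

**(c)** The first assertions are in Proposition 3.3. Put $\mu_t=|u(t)|^2dx+2\pi\sum\delta_{y_j}$, where the sum is over the real eigenvalues of $A_t$. That proposition and $W_tZ_t=TW_t$ give, for $\xi\ge0$,
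$$\langle Z_t(\xi)u_0,u_0\rangle=\langle T(\xi)u(t),u(t)\rangle+2\pi\sum_je^{-i\xi y_j}=\int e^{-i\xi x}\,d\mu_t .$$
The left side is continuous in $t$. By Lévy's continuity theorem, $\mu_t$ is narrowly continuous.

Finally, suppose $u(t_n)$ were bounded in some $H^s$, $s>0$, along regular times $t_n\to t_0$. Interpolating with the $H^{-1}$ convergence would give $u(t_n)\to u(t_0)$ in $L^2$, so $t_0$ would be regular. ∎

## 7. Proof of Theorem 3

Write $L=L_{u_0}$. By (3.2), for regular $t$,
$$\|1_{[\xi,\infty)}(D)u(t)\|=\|Z_t(\xi)u_0\|.\tag{7.1}$$

### Part (a)

As $t\to\pm\infty$, $A_t/2|t|\to\pm L$ on the core $\mathcal D$. By the Trotter–Kato theorem, $Z_t(\sigma/2|t|)\to e^{\mp i\sigma L}$ strongly. The adjoints converge too, because the limit is unitary. For fixed $\tau>0$ it follows that
$$\limsup_{|t|\to\infty}\ \sup_{\|g\|\le1}\ \frac1\tau\int_0^\tau|\langle Z_t(\sigma/2|t|)g,u_0\rangle|^2d\sigma\le\Big(\frac1{\tau^2}\int_0^\tau\!\!\int_0^\tau|\langle e^{i(\sigma-\sigma')L}u_0,u_0\rangle|^2d\sigma\,d\sigma'\Big)^{1/2}.$$
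The right side is the Hilbert–Schmidt norm of the limiting averaged operator. Since $L$ has no eigenvalue, it tends to $0$ as $\tau\to\infty$, by Wiener's theorem.

Cover $[0,\xi]$ by intervals of length $\tau/2|t|$ and use the semigroup property. For each fixed $\xi$ we obtain
$$\sup_{\|f\|\le1}\int_0^\xi|\langle Z_t(\eta)f,u_0\rangle|^2d\eta\to0\qquad\text{as }|t|\to\infty .$$
By (3.4), a unit eigenvector with real eigenvalue would make this integral equal to $2\pi\xi$. So $\mathcal T(u_0)$ is bounded.

Now let $u_0\in H^k_+$ with $k\ge1$. By (3.7) and (7.1),
$$\limsup_{|t|\to\infty}\|1_{[\xi,\infty)}(D)u(t)\|^2\le\xi^{-1}\langle(L+\kappa)u_0,u_0\rangle .$$
Hence $\{u(t):|t|\ge t_1\}$ is tame for some $t_1$. The conservation laws and (2.3) then bound this set successively in $H^1,\dots,H^k$.

### Part (b)

Let $L\varphi=\lambda\varphi$ with $\lambda<0$ and $\|\varphi\|=1$. We first show that approximate eigenvectors of $A_t$ near $\varphi$ force growth.

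Put $\eta_0=1/(2\|u_0\|^2)$. Suppose that $f_t\in\mathcal D$, $\omega_t\in\mathbb R$ and $\xi_t>0$ satisfy, as $|t|\to\infty$,
$$f_t\to\varphi,\qquad\xi_t\|(A_t-\omega_t)f_t\|\le\eta_0.\tag{7.2}$$
The contraction $Z=e^{i\xi_t\omega_t}Z_t(\xi_t)$ then satisfies $\|Z\varphi-\varphi\|\le\eta_0+o(1)$. Hence
$$\|Z^*\varphi-\varphi\|^2\le2-2\operatorname{Re}\langle Z\varphi,\varphi\rangle\le2\eta_0+o(1).$$
By (2.6), $\|Zu_0\|\ge|\langle u_0,Z^*\varphi\rangle|\ge\sqrt{2\pi}-1-o(1)>1$. So (7.1) gives
$$\|u(t)\|_{H^s}\ge\xi_t^{\,s}\qquad\text{for regular }t\text{ with }|t|\text{ large}.\tag{7.3}$$

It remains to construct $f_t$. The eigenvalue $\lambda$ is simple and isolated. Its projection $P$ and its reduced resolvent $S$, defined by $(L-\lambda)S=1-P$ and $SP=PS=0$, are contour integrals of resolvents. By (2.7) they map $\operatorname{Dom}G$ into $\mathcal D$. Hence $\varphi\in\mathcal D$ and $I_+\varphi=\lambda^{-1}I_+L\varphi=0$. In particular, $\gamma=\langle G\varphi,\varphi\rangle$ is real.

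Let $\varepsilon>0$. Since $(G-\gamma)\varphi\perp\varphi$ and $\mathcal D$ is a core for $L$, there is $\varphi_1\in\mathcal D$ with
$$\|(L-\lambda)\varphi_1+(G-\gamma)\varphi\|\le\varepsilon .$$
Take $f_t=\varphi+\varphi_1/2t$ and $\omega_t=2t\lambda+\gamma$. Then $\|(A_t-\omega_t)f_t\|\le\varepsilon+O(1/|t|)$, so (7.2) holds with $\xi_t=\eta_0/2\varepsilon$. Since $\varepsilon$ is arbitrary, (7.3) gives $\|u(t)\|_{H^s}\to\infty$.

Now suppose $u_0\in\operatorname{Dom}G^2$, which is the additional hypothesis in (b). Then $C$ preserves $\operatorname{Dom}G^j$ for $j\le2$. By (2.7) and induction, the resolvents are bounded on $\operatorname{Dom}G^j$ for $j\le3$, and so are $P$ and $S$. Thus $\varphi\in\operatorname{Dom}G^3$, and the vectors
$$\varphi_1=-SG\varphi,\qquad\varphi_2=-S(G-\gamma)\varphi_1$$
belong to $\mathcal D$. By (2.4), the number $\gamma_1=\langle G\varphi_1,\varphi\rangle=-\langle SG\varphi,G\varphi\rangle$ is real. Put
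$$f_t=\varphi+\frac{\varphi_1}{2t}+\frac{\varphi_2}{4t^2},\qquad\omega_t=2t\lambda+\gamma+\frac{\gamma_1}{2t}.$$
The terms of order $t$, $1$ and $t^{-1}$ in $(A_t-\omega_t)f_t$ cancel, leaving $O(t^{-2})$. So (7.2) holds with $\xi_t=ct^2$ for some $c>0$, and (7.3) gives $\|u(t)\|_{H^s}\gtrsim|t|^{2s}$.

### Part (c)

Having a negative eigenvalue means that $\langle L_uf,f\rangle<0$ for some $f\in H^1_+$. This is an open condition.

Next suppose $u_n\to u$ and $L_{u_n}\varphi_n=\lambda_n\varphi_n$, with $\|\varphi_n\|=1$. By (2.6), a subsequence of $(\varphi_n)$ has a nonzero weak limit $\varphi$. For $f\in H^1_+$,
$$\lambda_n\langle\varphi_n,f\rangle=\langle\varphi_n,L_{u_n}f\rangle\to\langle\varphi,L_uf\rangle .$$
So $\lambda_n$ converges and $\varphi$ is an eigenvector of $L_u$. Having no eigenvalue is therefore an open condition too.

Finally, let $u_0\in X$ with $L_{u_0}\ge0$, and let $0<c<1$. Suppose $\|v-cu_0\|<(1-c)\sqrt{2\pi}$. Then (2.1) and the triangle inequality give
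$$\|\Pi(\bar vf)\|<\langle Df,f\rangle^{1/2}\qquad\text{for all }0\ne f\in H^1_+ .$$
So $L_v$ has no eigenvalue in $(-\infty,0]$. By (4.4), $cu_0$ is a limit in $X$ of such $v$ that lie in $\mathcal G$ and have no positive eigenvalue either. Letting $c\to1$ completes the proof. ∎
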